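\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{microtype}
\usepackage{enumerate}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cost}{\operatorname{cost}}
\newcommand{\price}{\operatorname{price}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}

\title{Hypergraph Partitioning into $k$ Parts:\\
A Dichotomy and an Algorithm for Multiple Criteria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

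\maketitle

\begin{abstract}
A hypergraph partitioning problem asks for a partition of the vertices into
$k$ nonempty parts and charges each hyperedge its weight times
$\psi(\lambda)$, where $\lambda$ is the number of parts that it meets. We
consider fixed $k$ and unbounded rank. Previous polynomial-time algorithms
handle a single criterion and particular functions $\psi$ that lead to
submodular partition problems. With several criteria, the best published
algorithm is quasi-polynomial and covers only $k=2$~\cite{CCZ26}.

We determine the complexity for every $k$ and every nondecreasing $\psi$. If
\[
  \psi(j)=\psi(j+1)<\psi(j+2)\qquad\text{for some }j,
\]
the problem is NP-hard. Otherwise it is solvable in randomized polynomial
time, even with any fixed number of criteria: the whole Pareto front has
polynomial size and can be computed. The tractable objectives include ones,
such as $\lambda(\lambda-1)$ and $\min\{\lambda-1,2\}$, that are not submodular
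partition problems. They also include multicriteria hypergraph $k$-cut for
every fixed $k$.

The algorithm has two main components. First, it compares an unknown target
partition with a polynomial family of trial partitions. Either one of these is
at least as good as the target, or a constant fraction of their disagreement
with the target can be turned into safe contractions and safe restrictions of
labels. Second, it postpones every expensive guess until the instance has
shrunk enough to pay for it.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $H=(V,E)$ be a hypergraph with nonnegative weights $c(e)$, and let
$\psi\colon\{1,\ldots,k\}\to\mathbb Q$ be nondecreasing with $\psi(1)=0$. The
$\psi$-Partition problem asks for a partition $\cP$ of $V$ into $k$ nonempty
parts that minimizes
\[
  \sum_{e\in E}c(e)\,\psi\bigl(\lambda(e,\cP)\bigr),
\]
where $\lambda(e,\cP)$ is the number of parts that meet $e$. Veldt, Benson, and
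Kleinberg~\cite{VBK22} call such penalties cluster-based. They include the
usual objectives of hypergraph partitioning. Charging one for every
$\lambda\ge2$ gives Hypergraph $k$-Cut. Charging $\lambda$ for every
$\lambda\ge2$ gives the sum of the boundaries of the parts, a problem that goes
back to Lawler~\cite{Law73}. The penalties $\lambda-1$ and $\lambda(\lambda-1)$
model communication volume in parallel computation~\cite{FBFB13}. Throughout,
$k$ is fixed and hyperedges may have any size.

On graphs, all of these objectives are multiples of Minimum $k$-Cut.
Goldschmidt and Hochbaum~\cite{GH94} showed that it is polynomial for fixed
$k$, and Vaughn~\cite{Vau26} recently solved it in $\widetilde O_k(n^{k-1})$
time for $k\ge3$. In hypergraphs of bounded rank, every $\psi$ with $\psi(2)>0$
can be handled by listing the near-minimum $k$-cuts. With unbounded rank there
may be exponentially many of these, and the objectives have been studied
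separately.

Hypergraph $k$-Cut was solved in randomized polynomial time by Chandrasekaran,
Xu, and Yu~\cite{CXY21}, faster by Fox, Panigrahi, and Zhang~\cite{FPZ23}, and
deterministically by Chandrasekaran and Chekuri~\cite{CC22}. The sum of
boundaries and the penalty $\lambda-1$ are instances of Submodular
$k$-Partition, which minimizes $\sum_\ell f(V_\ell)$ for a submodular $f$.
Published algorithms solve that problem for $k=3$~\cite{OFN12},
$k=4$~\cite{HLMSX23}, and $k=5$~\cite{LSX26}; the last one also gives the sum of
boundaries for $k=6$. This approach cannot reach a general $\psi$. For $k\ge4$,
the objective is not a sum over the parts of any set function unless
$\psi(2)+\psi(4)=2\psi(3)$ (Observation~\ref{obs:nonseparable}).

Less is known when there are $t$ criteria, each with its own weights. Armon and
Zwick~\cite{AZ06} solved the budgeted problem for graphs and $k=2$. The Pareto
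front was later bounded for $k=2$ in hypergraphs of bounded
rank~\cite{AMMQ15,BCX23}. For unbounded rank, Chandrasekaran, Chekuri, and
Zhu~\cite{CCZ26} gave a randomized algorithm for $k=2$ that takes
$m^{O(t\log n)}$ time on $n$ vertices and $m$ hyperedges. We know of no
algorithm for $k\ge3$ with several criteria and unbounded rank.

\paragraph{Our results.}
We classify all of these problems. Say that $\psi$ has a \emph{delayed rise} if
$\psi(j)=\psi(j+1)<\psi(j+2)$ for some $j$. A function without one increases
strictly up to some point and is constant afterwards.

\begin{theorem}[Informal]
\label{thm:informal}
Fix $k\ge2$ and a nondecreasing $\psi$. If $\psi$ has a delayed rise, then
$\psi$-Partition is NP-hard. Otherwise, for every fixed number of criteria, the
Pareto front has polynomially many points, and a partition attaining each point
can be found in randomized polynomial time.
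\end{theorem}

Thus submodularity is not what makes these problems tractable. The convex
penalty $\lambda(\lambda-1)$ is tractable for every $k$, and so is the
truncated penalty $\min\{\lambda-1,2\}$. For $k=4$, the values $(0,1,2,2)$ give
a tractable problem, while $(0,1,1,2)$ give an NP-hard one.

Different criteria and different hyperedges may use different functions from a
fixed finite family. Each hyperedge may also have its own nondecreasing concave
function as part of the input. For example, one can minimize the $\lambda-1$
objective exactly, subject to budgets on two different $k$-cut objectives. The
submodular objectives and the two-part problem discussed above are special
cases.

The algorithm is randomized, and we have not optimized its exponent. It needs
an explicit hypergraph and does not apply to submodular functions given by an
oracle. We do not classify nonmonotone $\psi$.

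\paragraph{Either a solution or a safe update.}
Our approach resembles an argument from Vaughn's $k$-cut
algorithm~\cite{Vau26}. That algorithm selects candidate cuts by rank, without
knowing the optimum value. If too many candidates are light, it assembles an
optimum directly, for example from $k-1$ disjoint pieces. Its $3$-cut routine
compares the optimum with other valid partitions and concludes that a constant
fraction of a known set of edges stays inside an optimum part.

We prove a similar alternative for whole partitions. Fix a target partition. The
algorithm maintains groups of vertices, each with a list of target parts that
might contain it. A \emph{test} picks $k-1$ groups and, from the list of each,
two labels, so that the pairs form a tree on the $k$ labels. It defines a trial
partition, in which the chosen groups are cut off from the rest. It also
predicts which target parts each hyperedge meets.

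If the predicted cost is no larger than that of the target in every criterion,
the trial partition is an answer. Otherwise the test overestimates some
criterion. Because $\psi$ has no delayed rise, every underestimate on a
hyperedge lowers the predicted cost by a definite amount. A constant fraction
of the wrong predictions must therefore contain a label that they should not.
Learning the truth about such a hyperedge either removes one of the test's
labels or merges one of its groups. When no test is left, the target has been
separated into at least two unions of parts, and we repeat.

\paragraph{Postponing expensive guesses.}
In the easy case, one test predicts most hyperedges correctly. We sample
hyperedges and trust its predictions, in the manner of random
contraction~\cite{KS96,GKP17}. This makes constant progress with constant
probability.

In the hard case, almost all tests make the same few mistakes. These are hidden
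among many hyperedges on which the tests are right. Guessing one mistake can
cost a polynomial factor. With a single cut criterion, the damped sampling
of~\cite{CXY21} recovers that cost from the drop in the number of vertices.
With several criteria, the guess may remove only a constant fraction of the
tests, and paying for it $\log n$ times gives a quasi-polynomial bound.

We instead set the affected tests aside and do not yet identify the mistake.
The guess is made only when the remaining instance is about as small as the set
of stored tests that could expose the mistake. Its cost is then at most a
constant times the factor by which the instance shrank in the meantime. Each
criterion has at most one postponed guess at a time, so these factors
telescope.

Working on the criterion violated by the most candidates follows Aissi,
Mahjoub, and Ravi~\cite{AMR17} and~\cite{BCX23,CCZ26}, whose candidates are
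single vertices. For two-part cuts and single vertices,
Lemma~\ref{lem:heavy} is the inequality behind the singleton-infeasibility
bound of~\cite{CCZ26}.

\paragraph{Organization.}
Section~\ref{sec:prelim} defines the cost model. Section~\ref{sec:tests}
introduces tests and the updates that they justify. Section~\ref{sec:algorithm}
states the algorithm, and Section~\ref{sec:analysis} bounds its success
probability. Section~\ref{sec:dichotomy} proves hardness and completes the
classification. The only external result that we use is the NP-hardness of
no-rainbow coloring~\cite{Zhu21}.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Conventions.}
Write $[k]:=\{1,\ldots,k\}$ and $n:=|V|$, and assume $n\ge k\ge2$. A
$k$-partition is a partition of $V$ into exactly $k$ nonempty parts. For
$X\subseteq V$, let $\lambda(X,\cP)$ be the number of parts of $\cP$ that meet
$X$. Vectors are compared coordinatewise, and logarithms have base two.

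Numbers are rational and given in binary, and $L$ is the input length. Random
choices with rational probabilities can be made exactly in expected time
polynomial in their bit length. Running times are meant in expectation.

\paragraph{Terms and criteria.}
We let every hyperedge carry its own penalty function.

\begin{definition}[Regular terms]
\label{def:regular}
A \emph{term} $e$ consists of a nonempty set $V(e)\subseteq V$ and a function
$\varphi_e\colon[k]\to\mathbb Q$ with $\varphi_e(1)=0$. For an integer $B\ge1$,
it is \emph{$B$-regular} if there are a \emph{cap} $j_e\in[k-1]$ and a
\emph{weight} $w_e>0$ such that
\[
  \varphi_e(l+1)-\varphi_e(l)\ge w_e\quad(1\le l\le j_e),
  \qquad
  \varphi_e(l)=\varphi_e(j_e+1)\le Bw_e\quad(j_e<l\le k).
\]
\end{definition}

One may take $w_e$ to be the smallest positive increment of $\varphi_e$. For a
set $Y$ of terms, write $w(Y):=\sum_{e\in Y}w_e$.

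An instance consists of disjoint sets $E_1,\ldots,E_t$ of $B$-regular terms,
with $m\ge1$ terms in total. Different terms may have the same vertex set. The
\emph{criteria} are
\[
  \cost_i(\cP):=\sum_{e\in E_i}\varphi_e\bigl(\lambda(V(e),\cP)\bigr),
  \qquad i\in[t],
\]
and $\cost(\cP)$ is the vector of these values. The \emph{Pareto front} is the
set of minimal vectors among the costs of all $k$-partitions.

\paragraph{Halves.}
Let the elements of a finite set have positive masses, and let $g$ be a real
function on the set. Fix a weighted median $h$ of $g$. The \emph{lower half}
under $g$ consists of the elements with $g\le h$, and the \emph{upper half} of
those with $g\ge h$. Each has at least half of the total mass. To \emph{draw by
mass} is to choose an element with probability proportional to its mass.

\section{Tests and Safe Updates}
\label{sec:tests}

Throughout Sections~\ref{sec:tests}--\ref{sec:analysis}, fix a \emph{target}
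$k$-partition $\cP^*=(V_1,\ldots,V_k)$ and put $\beta:=B+1$. The target is used
only in the analysis. Elements of $[k]$ are called \emph{labels}.

\subsection{Groups, Lists, and Blocks}

A \emph{state} consists of a partition of the labels into \emph{blocks} and a
partition of $V$ into \emph{groups}. Every group has a \emph{representative}
vertex and a nonempty \emph{list} of labels, all from one block. The
\emph{region} $U_C$ of a block $C$ is the union of the groups whose lists lie
in $C$. Initially there is one block, every group is a single vertex, and every
list is $[k]$.

A state is \emph{consistent} if every group lies inside a target part whose
label is on its list. In that case $U_C=\bigcup_{\ell\in C}V_\ell$ for every
block $C$. The initial state is consistent.

A \emph{stage} is a period during which the blocks do not change. Within a
stage, we only shrink lists and merge groups from the same region. A merged
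group receives the intersection of the lists and the representative of a
\emph{smallest} constituent. Hence a representative that survives a merge of
two or more groups sees its group at least double.

\begin{definition}[Tests]
Suppose there are $b<k$ blocks. A \emph{test} is a set $z$ of $k-b$ pairs
$(v,A)$ in which the vertices $v$ are distinct and the sets $A$ are two-element
sets of labels that form a spanning tree on every block.

Let $Z(v)$ denote the group containing $v$. The test is \emph{alive} if, for
every $(v,A)\in z$, the vertex $v$ represents $Z(v)$ and $A$ is contained in
the list of $Z(v)$. Otherwise it is \emph{dead}. The \emph{mass} of an alive
test is
\[
  \omega(z):=\prod_{(v,A)\in z}\frac1{|Z(v)|}.
\]
Its \emph{trial partition} $\cQ_z$ consists of the groups $Z(v)$ for
$(v,A)\in z$ and, for each block $C$, the remainder of $U_C$.
\end{definition}

There are at most $(nk^2)^{k-1}\le n^{3k}$ tests in a stage, and every mass
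lies between $n^{-k}$ and $1$. Within a stage, masses never increase and dead
tests stay dead.

In a consistent state, $U_C$ contains at least $|C|$ groups, and a test uses
$|C|-1$ of them. All remainders are therefore nonempty, so $\cQ_z$ is a
$k$-partition.

\subsection{Footprints}

Consider a consistent state and a term $e$. Call a block \emph{relevant} to $e$
if its region meets $V(e)$. For $S\subseteq[k]$, put
\[
  \lambda_e(S):=\sum_{C\text{ relevant to }e}\max\{1,|S\cap C|\}.
\]
We define a set $S_*(e)$ for the target and a set $S_z(e)$ for each alive test
$z$, one block $C$ at a time.
\begin{itemize}
\item If $V(e)\cap U_C$ meets at least two target parts, then $S_*(e)\cap C$
consists of their labels. Otherwise it is empty.
\item If $V(e)\cap U_C$ meets at least two parts of $\cQ_z$, then
$S_z(e)\cap C$ is the union of the sets $A$ over all $(v,A)\in z$ such that
$A\subseteq C$ and $Z(v)$ meets $V(e)$. Otherwise it is empty.
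\end{itemize}
Both sets meet only relevant blocks, and neither meets a block in exactly one
label.

\begin{definition}[Footprints and prices]
The \emph{footprint} $F_z(e)$ is $S_z(e)$ if $\lambda_e(S_z(e))\le j_e$, and is
the symbol $\top$ otherwise. Define $F_*(e)$ from $S_*(e)$ in the same way.
Footprints are ordered by inclusion, with $\top$ above every set.

Put $\pi_e(S):=\varphi_e(\lambda_e(S))$ and $\pi_e(\top):=\varphi_e(j_e+1)$. For
a vector $F$ of footprints indexed by the terms, put
$\price_i(F):=\sum_{e\in E_i}\pi_e(F(e))$.
\end{definition}

The algorithm can compute $F_z$ from the state. The vector $F_*$ is unknown to
it, but stays fixed throughout a stage.

\begin{lemma}[Prices]
\label{lem:prices}
In a consistent state, the following hold for every alive test $z$.
\begin{enumerate}[(a)]
\item $\price_i(F_*)=\cost_i(\cP^*)$ and $\price_i(F_z)\ge\cost_i(\cQ_z)$ for
all $i$.
\item If $F_z(e)<F_*(e)$, then $\pi_e(F_z(e))\le\pi_e(F_*(e))-w_e$.
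\end{enumerate}
\end{lemma}

\begin{proof}
Since $\varphi_e$ is constant above the cap, replacing a set by $\top$ does not
change its price. By definition, $\lambda_e(S_*(e))=\lambda(V(e),\cP^*)$.
Suppose $V(e)\cap U_C$ meets $q\ge2$ parts of $\cQ_z$. At least $q-1$ of them
are groups of the test. Their label pairs are distinct edges of a tree, so they
cover at least $q$ labels. Hence $\lambda_e(S_z(e))\ge\lambda(V(e),\cQ_z)$,
which proves (a).

For (b), the footprint $F_z(e)$ is a set with $\lambda_e(F_z(e))\le j_e$. If
$F_*(e)=\top$, the claim follows from Definition~\ref{def:regular}. Otherwise
$F_*(e)$ has more labels than $F_z(e)$ in some relevant block, and it has at
least two there. Thus $\lambda_e(F_z(e))<\lambda_e(F_*(e))\le j_e$, and the
claim follows again.
\end{proof}

For footprint vectors $F$ and $F'$, define
\[
  d_i(F,F'):=w\bigl(\{e\in E_i:F(e)\ne F'(e)\}\bigr),
  \qquad
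  x_i(F,F'):=w\bigl(\{e\in E_i:F(e)\not\le F'(e)\}\bigr).
\]
The function $d_i$ is a weighted Hamming distance, so it satisfies the triangle
inequality.

A term $e$ \emph{refutes} $z$ if $F_z(e)\not\le F_*(e)$. An alive test is
\emph{$i$-heavy} if $\price_i(F_z)>\cost_i(\cP^*)$.

\begin{lemma}[A solution or many refutations]
\label{lem:heavy}
Let $z$ be alive in a consistent state. If $z$ is not $i$-heavy for any $i$,
then $\cost(\cQ_z)\le\cost(\cP^*)$. If $z$ is $i$-heavy, then
\[
  0<d_i(F_z,F_*)\le\beta\,x_i(F_z,F_*).
\]
\end{lemma}

\begin{proof}
The first claim is Lemma~\ref{lem:prices}(a). For the second, write
$d:=d_i(F_z,F_*)$ and $a:=x_i(F_z,F_*)$. A refuting term contributes at most
$Bw_e$ to $\price_i(F_z)-\price_i(F_*)$. Every other term on which the
footprints differ contributes at most $-w_e$, by Lemma~\ref{lem:prices}(b).
Therefore $0<Ba-(d-a)$. It follows that $d<\beta a$ and $d\ge a>0$.
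\end{proof}

\subsection{Two Safe Updates}

We use two operations on states.
\begin{itemize}
\item $\textsc{Resolve}(e,\tau)$, for $\tau\subseteq[k]$, intersects the list
of every group meeting $V(e)$ with $\tau$.
\item $\textsc{Enforce}(e,S)$ does nothing if $S=\top$. Otherwise, for each
relevant block $C$, it takes the groups in $U_C$ that meet $V(e)$. If
$S\cap C=\emptyset$, it merges them. If not, it intersects their lists with
$S$.
\end{itemize}
The \emph{type} of $e$ is the set of labels of the target parts that meet
$V(e)$.

\begin{lemma}[Safe updates]
\label{lem:updates}
Start from a consistent state.
\begin{enumerate}[(a)]
\item If $\tau$ is the type of $e$, then $\textsc{Resolve}(e,\tau)$ preserves
consistency. Afterwards, every test that $e$ refuted at any earlier consistent
state of the stage, including the current one, is dead.
\item Let $Y$ be a set of terms. Executing $\textsc{Enforce}(e,F_*(e))$ for all
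$e\in Y$, in any order, preserves consistency. Every test that was refuted by
some $e\in Y$ beforehand is then dead or has at most half of its former mass.
\end{enumerate}
\end{lemma}

\begin{proof}
A group that meets $V(e)$ lies in a target part whose label belongs to the type
of $e$. Suppose $F_*(e)\ne\top$ and $C$ is relevant. If $F_*(e)\cap C$ is
empty, then $V(e)\cap U_C$ lies in one target part. Otherwise $F_*(e)\cap C$ is
the type of $e$ restricted to $C$. Both operations therefore preserve
consistency.

Suppose that $e$ refutes $z$ in some state. Then $F_*(e)\ne\top$, so
$F_*(e)=S_*(e)$. If $S_z(e)\subseteq S_*(e)$, then
$\lambda_e(S_z(e))\le\lambda_e(S_*(e))\le j_e$ and hence $F_z(e)\le F_*(e)$, a
contradiction. Consequently there are a pair $(v,A)\in z$ and a block
$C\supseteq A$ such that, with $Z$ denoting the group of $v$ in that state,
\[
  Z\cap V(e)\ne\emptyset,
  \qquad
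  V(e)\cap U_C\not\subseteq Z,
  \qquad
  A\not\subseteq S_*(e).
\]
The group of $v$ contains $Z$ at all later times.

For (a), the set $\tau\cap C$ either equals $S_*(e)\cap C$ or has one element.
In neither case does it contain $A$. The update therefore leaves a list for
$Z(v)$ that does not contain $A$, so $z$ is dead.

For (b), if $S_*(e)\cap C\ne\emptyset$, then enforcing $e$ again leaves a list
that does not contain $A$. Otherwise, the group of $v$ ends up containing
$V(e)\cap U_C$ and is strictly larger than $Z$. Either $v$ is no longer its
representative, or its size has at least doubled.
\end{proof}

\subsection{Ending a Stage}

The operation $\textsc{Split}$ greedily builds a maximal family of pairs
$(v,A)$ with the following properties. The vertices $v$ are distinct
representatives, each $A$ is a two-element subset of the list of $Z(v)$, and
the sets $A$ are distinct edges of a forest on $[k]$. For each chosen $v$, it
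replaces the list of $Z(v)$ by one uniformly random label from that list. The
components of the forest become the new blocks.

\begin{lemma}[Splitting the blocks]
\label{lem:split}
Suppose the state is consistent, there are $b<k$ blocks, and no test is alive.
Then $\textsc{Split}$ produces a state with more than $b$ blocks. If every
chosen group receives its target label, the new state is consistent. This
happens with probability at least $k^{-k}$.
\end{lemma}

\begin{proof}
Every chosen set $A$ lies in a block. A family of $k-b$ pairs would therefore
be an alive test. Hence there are fewer pairs, and the forest has more than $b$
components. By maximality, the list of every unchosen group lies in one
component. The chosen groups receive lists of size one, so the result is a
state. Fewer than $k$ labels are guessed, each from at most $k$ possibilities.
\end{proof}

\section{The Algorithm}
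\label{sec:algorithm}

Set
\[
  \kappa:=\frac1{64\beta t},
  \qquad
  R:=\left\lceil\frac2\kappa\,(4k\log n+1)\right\rceil.
\]
Besides the state, the algorithm keeps one \emph{ledger} for each criterion. A
ledger is either closed or open. An open ledger $i$ has a \emph{reference
vector} $D_i$ of footprints and a set of \emph{stored} tests. A test is stored
together with its current mass and footprint vector. These records are not
updated, even if the test later dies. Closing a ledger discards its contents.

A test is \emph{active} if it is alive and not stored. Let $\theta$ be the
total mass of the active tests.

\paragraph{Preparing a move.}
Two of the moves begin with the following steps for a criterion $i$.
\begin{enumerate}
\item Sort the active tests by nonincreasing $\price_i(F_z)$, with a fixed rule
for ties. Let $N$ be the shortest prefix of mass at least $\theta/t$.
\item If ledger $i$ is open, set $D:=D_i$. Otherwise draw $z_0\in N$ by mass
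and set $D:=F_{z_0}$.
\item Draw a \emph{pivot} $z_1\in N$ by mass and set $\xi:=x_i(F_{z_1},D)$.
\end{enumerate}
The first step uses only the order of the prices, so the algorithm needs no
estimate of the target's cost.

\paragraph{The moves.}
There are $3t+1$ moves.
\begin{description}
\item[$\textsc{Sample}(i)$.] Prepare. Select each $e\in E_i$ independently with
probability $w_e/(w_e+\xi)$. Execute $\textsc{Enforce}(e,D(e))$ for the
selected terms in a fixed order.

\item[$\textsc{Store}(i)$.] Prepare. If ledger $i$ is closed, open it with
$D_i:=D$. Store in it every $z\in N$ with $x_i(F_z,D)\le\xi$.

\item[$\textsc{Reveal}(i)$.] Draw a test from ledger $i$ by stored mass. Among
the terms of $E_i$ on which its stored footprint differs from $D_i$, draw a
term $p$ with probability proportional to $w_p$. Draw a uniformly random
$\tau\subseteq[k]$, execute $\textsc{Resolve}(p,\tau)$, and close the ledger.

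\item[$\textsc{Stop}$.] For each open ledger $i$, draw a uniformly random term
$p_i\in E_i$. Then toss a fair coin. On heads, return $\cQ_z$ for a uniformly
random active test $z$. On tails, execute $\textsc{Resolve}(p_i,\tau_i)$ for
each open ledger $i$ with a uniformly random $\tau_i\subseteq[k]$, close all
ledgers, and execute $\textsc{Split}$.
\end{description}

To \emph{give up} is to return an arbitrary fixed $k$-partition. The algorithm
gives up if it must draw from an empty set, if a list becomes empty, if
$\textsc{Split}$ fails to increase the number of blocks, or if it is about to
return something other than a $k$-partition.

\begin{algorithm}[ht]
\caption{$\textsc{Partition}(V,E_1,\ldots,E_t,k)$}
\label{alg:partition}
\begin{algorithmic}[1]
\Require Sets $E_1,\ldots,E_t$ of $B$-regular terms on $V$.
\Ensure A $k$-partition of $V$.
\State Begin with the initial state and all ledgers closed.
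\While{there are fewer than $k$ blocks}
  \For{at most $3R+3$ rounds}
    \State Execute one of the $3t+1$ moves, chosen uniformly at random.
    \State If the move was $\textsc{Stop}$, leave the inner loop.
  \EndFor
  \State If no $\textsc{Stop}$ was executed in this stage, give up.
\EndWhile
\State \Return the $k$ regions.
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Running time]
\label{lem:time}
Algorithm~\ref{alg:partition} runs in $n^{O(k)}(BtL)^{O(1)}$ time.
\end{lemma}

\begin{proof}
There are at most $k-1$ stages, each with $O(Btk\log n)$ rounds. A round
examines at most $n^{3k}$ tests and spends polynomial time on each. All masses
have the common denominator $(n!)^k$, so every probability has polynomial bit
length.
\end{proof}

\section{The Success Probability}
\label{sec:analysis}

We first describe a random process that knows the target and makes only safe
moves. We show that it succeeds with probability at least $2^{-k}$. We then
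show that Algorithm~\ref{alg:partition} reproduces each of its successful runs
with at most a polynomial loss in probability.

\subsection{The Guided Process}
\label{subsec:guided}

The \emph{guided process} uses the moves and the round limit of
Algorithm~\ref{alg:partition}. When it opens ledger $i$, it also chooses a
\emph{pending term} $p_i\in E_i$. This is the term that it will later use in
$\textsc{Reveal}(i)$ or $\textsc{Stop}$.

Statements about stored tests always refer to their stored masses and
footprints. For an open ledger $i$, let
\begin{itemize}
\item $W_i$ be the total stored mass,
\item $s_i$ be the stored mass that $p_i$ does not refute, and
\item $u_i$ be the stored mass whose footprint differs from $D_i$ at $p_i$.
\end{itemize}
The \emph{potential} is
\[
  \Phi:=\theta+\sum_{i\text{ open}}s_i.
\]
At the start of a stage, $\Phi\le n^{3k}$. Whenever $\Phi$ is positive, it is
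at least $n^{-k}$.

In each round, the process applies the first applicable rule below. Choices not
specified as random are made by a fixed rule.

\paragraph{Rule 1: stopping.}
If $\Phi=0$, or if some active test is heavy for no criterion, execute
$\textsc{Stop}$ with the pending terms. In the first case take tails, and use
the true types and the target labels. In the second case take heads, and return
the trial partition of such a test.

\paragraph{Rule 2: revealing.}
If some open ledger has $u_i\ge\kappa\Phi$, execute $\textsc{Reveal}(i)$ with
$p_i$ and its true type.

\paragraph{Rule 3: sampling or storing.}
Every active test is now heavy for some criterion, and
Lemma~\ref{lem:invariants} will show that $\theta>0$. Choose $i$ such that the
$i$-heavy active tests have mass at least $\theta/t$. They form a prefix of the
order by $\price_i$, so every test in $N$ is $i$-heavy. Let $\nu\ge\theta/t$ be
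the mass of $N$, and abbreviate
\[
  d(z):=d_i(F_z,F_*),\qquad a(z):=x_i(F_z,F_*).
\]

If ledger $i$ is closed, draw $z_0$ by mass from the lower half of $N$ under
$d$. In both cases, the reference vector $D$ is now determined. Put
\[
  Y:=\{e\in E_i:D(e)\ne F_*(e)\},\qquad \alpha:=w(Y).
\]
The vector $D$ was the footprint vector of an $i$-heavy test in this stage, so
$\alpha>0$. If the ledger is closed, then tests with $d(z)\ge\alpha$ make up at
least half of the mass of $N$.

For $z\in N$, let $x(z):=x_i(F_z,D)$, and let $y(z)$ be the weight of the terms
in $E_i\setminus Y$ that refute $z$. Since $D$ and $F_*$ agree on
$E_i\setminus Y$,
\begin{equation}
\label{eq:xy}
  y(z)\le x(z)\le y(z)+\alpha,
  \qquad
  y(z)\le a(z)\le y(z)+\alpha.
\end{equation}
Call $z$ \emph{far} if $y(z)\ge\alpha/(2\beta)$, and \emph{near} otherwise.

\smallskip\noindent\emph{Rule 3a: the far tests have mass at least $\nu/4$.}
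Execute $\textsc{Sample}(i)$. Draw the pivot by mass from the lower half of the
far tests under $x$. Select terms of $E_i\setminus Y$ with their usual
probabilities, and select no term of $Y$. By~\eqref{eq:xy},
\begin{equation}
\label{eq:far}
  \xi\ge\frac{\alpha}{2\beta}.
\end{equation}

\smallskip\noindent\emph{Rule 3b: the far tests have mass below $\nu/4$.}
If ledger $i$ is open, let $G$ be the set of near tests. If it is closed, let
$G$ be the set of near tests with $d(z)\ge\alpha$. In either case $G$ has mass
at least $\nu/4$. Execute $\textsc{Store}(i)$, drawing the pivot by mass from
the upper half of $G$ under $x$. The newly stored set contains the lower half
of $G$ under $x$, so its mass is at least $\nu/8$. By~\eqref{eq:xy},
\begin{equation}
\label{eq:near}
  \xi<2\alpha.
\end{equation}
If this move opens the ledger, let $Y'$ consist of the terms in $Y$ that refute
stored mass at least $\nu/(32\beta)$. Draw the pending term $p_i\in Y'$ with
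probability proportional to its weight.

\begin{lemma}[Supply of pending terms]
\label{lem:pending}
When Rule 3b opens a ledger, $w(Y')\ge\alpha/(32\beta)$.
\end{lemma}

\begin{proof}
Every $z\in G$ has $a(z)\ge d(z)/\beta\ge\alpha/\beta$ by
Lemma~\ref{lem:heavy}, and $y(z)<\alpha/(2\beta)$. Thus the terms of $Y$ that
refute $z$ have weight at least $\alpha/(2\beta)$. Let $r(e)$ be the stored
mass refuted by $e$. Summing over the lower half of $G$ gives
\[
  \sum_{e\in Y}w_e\,r(e)\ge\frac{\nu}{8}\cdot\frac{\alpha}{2\beta}
  =\frac{\nu\alpha}{16\beta}.
\]
Terms outside $Y'$ contribute at most $\nu\alpha/(32\beta)$. Since
$r(e)\le\nu$, the claim follows.
\end{proof}

\subsection{Progress of the Guided Process}

For an open ledger $i$, write $\alpha_i:=d_i(D_i,F_*)$. Let
$\Phi_i^{\mathrm{open}}$ be the potential just before the ledger was opened.

\begin{lemma}[Invariants]
\label{lem:invariants}
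The following hold during each stage of the guided process.
\begin{enumerate}[(a)]
\item The state is consistent, and $\Phi$ never increases.
\item Every footprint vector $F$ stored in ledger $i$ satisfies
$d_i(F,D_i)\le4\beta\alpha_i$.
\item Every open ledger satisfies $W_i-s_i\ge\kappa\Phi$ and
$W_i\le\Phi_i^{\mathrm{open}}$.
\item Whenever Rule 3 applies, every open ledger has
$D_i(p_i)\not\le F_*(p_i)$. Moreover, $\theta\ge\Phi/2$, and hence
$\nu\ge\Phi/(2t)$.
\end{enumerate}
A $\textsc{Stop}$ either returns a $k$-partition of cost at most
$\cost(\cP^*)$ or produces a consistent state with more blocks.
\end{lemma}

\begin{proof}
We use induction on the rounds, starting with (d). Suppose Rule 3 applies and
ledger $i$ is open. If $D_i(p_i)\le F_*(p_i)$, then every stored test refuted
by $p_i$ differs from $D_i$ at $p_i$. By (c), this gives
$u_i\ge W_i-s_i\ge\kappa\Phi$, so Rule 2 would have applied. Thus
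$D_i(p_i)\not\le F_*(p_i)$, and $p_i$ refutes every stored test that agrees
with $D_i$ at $p_i$. Consequently $s_i\le u_i<\kappa\Phi$, and
$\theta\ge(1-t\kappa)\Phi\ge\Phi/2$.

For (a), Rule 3a enforces only true footprints, and Rule 2 resolves a term with
its true type. Both preserve consistency by Lemma~\ref{lem:updates}. Sampling
cannot increase $\theta$ and leaves every $s_i$ unchanged. Storing lowers
$\Phi$ by exactly the newly stored mass that the pending term refutes. When
ledger $i$ is revealed, all of its tests refuted by $p_i$ are dead, by
Lemma~\ref{lem:updates}(a). The tests that become active therefore have total
mass at most $s_i$.

For (b), a test stored by Rule 3b has $x(z)\le\xi<2\alpha_i$
by~\eqref{eq:near}. Then $a(z)<3\alpha_i$ by~\eqref{eq:xy}, and
$d(z)<3\beta\alpha_i$ by Lemma~\ref{lem:heavy}. The triangle inequality gives
$d_i(F_z,D_i)\le3\beta\alpha_i+\alpha_i\le4\beta\alpha_i$.

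For (c), the pending term refutes stored mass at least
$\nu/(32\beta)\ge\kappa\Phi_i^{\mathrm{open}}$ when the ledger is opened.
Afterwards, the refuted mass $W_i-s_i$ can only grow and $\Phi$ can only fall.
All refuted mass was subtracted from $\Phi$ when it was stored, so
$W_i-s_i\le\Phi_i^{\mathrm{open}}-\Phi$. Adding $s_i\le\Phi$ gives
$W_i\le\Phi_i^{\mathrm{open}}$.

Finally, consider a $\textsc{Stop}$. If it returns a trial partition, apply
Lemma~\ref{lem:heavy}. Otherwise $\Phi=0$, so there are no active tests and
every stored test is refuted by the pending term of its ledger. After these
terms are resolved, no test is alive, and Lemma~\ref{lem:split} applies.
\end{proof}

\begin{lemma}[Progress in one round]
\label{lem:progress}
Suppose Rule 3 changes the potential from $\Phi$ to $\Phi'$.
\begin{enumerate}[(a)]
\item Under Rule 3a, $\mathbb E[\Phi']\le(1-\kappa/2)\Phi$.
\item If Rule 3b opens a ledger, then $\Phi'\le(1-\kappa)\Phi$.
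\item If Rule 3b adds to an open ledger, then either $\Phi'\le(1-\kappa)\Phi$,
or Rule 1 or Rule 2 applies in the next round.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), fix the reference vector and the pivot, and let $z$ belong to the
upper half of the far tests under $x$. By~\eqref{eq:xy},
$\xi\le x(z)\le(2\beta+1)y(z)$. A term $e\in E_i\setminus Y$ is left unselected
with probability $1/(1+w_e/\xi)$. Since
$\prod_e(1+w_e/\xi)\ge1+\sum_ew_e/\xi$, some term that refutes $z$ is selected
with probability at least
\[
  1-\frac1{1+y(z)/\xi}\ge\frac1{2\beta+2}\ge\frac1{4\beta}.
\]
In that event, $z$ loses at least half of its mass by
Lemma~\ref{lem:updates}(b). These tests have total mass at least $\nu/8$. The
expected decrease in potential is therefore at least
$\nu/(64\beta)\ge\kappa\Phi/2$.

For (b), the pending term refutes newly stored mass at least
$\nu/(32\beta)\ge\kappa\Phi$.

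For (c), the newly stored mass is at least
$\nu/8\ge\Phi/(16t)\ge2\kappa\Phi$. By Lemma~\ref{lem:invariants}(d), each of
these tests is refuted by $p_i$ or differs from $D_i$ at $p_i$. Hence either
the potential drops by at least $\kappa\Phi$, or $u_i\ge\kappa\Phi\ge\kappa\Phi'$
after the move.
\end{proof}

\begin{lemma}[Length of a stage]
\label{lem:stage}
Conditional on all earlier stages, a stage of the guided process executes
$\textsc{Stop}$ within $3R+3$ rounds with probability at least $1/2$.
\end{lemma}

\begin{proof}
Call a round \emph{productive} if it uses Rule 3a, or if it uses Rule 3b and
lowers the potential to at most $(1-\kappa)\Phi$. Let $q$ count the productive
rounds so far. By Lemmas~\ref{lem:invariants}(a) and~\ref{lem:progress}, the
quantity
\[
  M:=\Phi\,(1-\kappa/2)^{-q},
\]
frozen when the stage stops, is a nonnegative supermartingale. Its initial
value is at most $n^{3k}$.

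Suppose none of the first $3R+3$ rounds is a $\textsc{Stop}$, and consider the
first $3R+2$ of them. Each $\textsc{Reveal}$ closes a ledger opened in a
productive round, so there are at most $q$ such moves. Each unproductive
$\textsc{Store}$ is followed immediately by a $\textsc{Reveal}$, so there are
at most $q+1$ of those. Hence $3R+2\le3q+1$, and $q\ge R$.

The potential is still positive after these rounds, so it is at least $n^{-k}$.
By the choice of $R$,
\[
  M\ge n^{-k}e^{\kappa R/2}\ge2n^{3k}.
\]
Markov's inequality bounds the probability of this event by $1/2$.
\end{proof}

Call a guided run \emph{successful} if every stage that it starts ends with a
$\textsc{Stop}$. Such a run returns either a trial partition of cost at most
$\cost(\cP^*)$ or the regions of a consistent state with $k$ blocks. In the
latter case it returns $\cP^*$ itself. There are fewer than $k$ stages, so the
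guided process is successful with probability at least $2^{-k}$.

\subsection{Removing the Guidance}

The \emph{transcript} of a run lists its moves and the choices made within
them. For $\textsc{Reveal}$, it records only the term and the label set, not
the intermediate test. A transcript determines the sequence of states and the
output.

In a guided run, a pending term enters the transcript when its ledger is
revealed or the stage stops. Every random choice of a successful guided run is
therefore recorded. Distinct successful runs have distinct transcripts.

\begin{lemma}[Cost of guessing]
\label{lem:guessing}
There is a $\gamma_0=O\bigl(Btk^2(B+k+\log t)\bigr)$ with the following
property. If a successful guided run has probability $\rho$, then
Algorithm~\ref{alg:partition} produces its transcript with probability at least
$n^{-\gamma_0}m^{-kt}\rho$.
\end{lemma}

\begin{proof}
Both probabilities are products over the choices in the run. We compare their
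factors, matching the guided choice of a pending term with the algorithm's
later draw of that term. Each statement below is a lower bound on the
algorithm's factor divided by the guided factor.

The choice of a move contributes $1/(3t+1)$. The guided process draws $z_0$
from a subset with at least half of the mass of $N$, and it draws the pivot
from a subset with at least an eighth of that mass. Preparing a move therefore
contributes at least $1/16$.

In $\textsc{Sample}(i)$, the algorithm must also avoid $Y$.
By~\eqref{eq:far}, this contributes
\[
  \prod_{e\in Y}\frac1{1+w_e/\xi}\ge e^{-\alpha/\xi}\ge e^{-2\beta}.
\]

Now consider $\textsc{Reveal}(i)$ at potential $\Phi$. By
Lemma~\ref{lem:pending}, the guided process chose $p_i$ with probability at
most $32\beta w_{p_i}/\alpha_i$. The algorithm draws a stored test that differs
from $D_i$ at $p_i$ with probability $u_i/W_i$. By
Lemma~\ref{lem:invariants}(b), it then draws $p_i$ with probability at least
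$w_{p_i}/(4\beta\alpha_i)$. It guesses the type with probability $2^{-k}$. Rule
2 and Lemma~\ref{lem:invariants}(c) show that the contribution is at least
\begin{equation}
\label{eq:reveal}
  \frac{2^{-k}}{128\beta^2}\cdot\frac{u_i}{W_i}
  \ge
  \frac{2^{-k}\kappa}{128\beta^2}\cdot\frac{\Phi}{\Phi_i^{\mathrm{open}}}.
\end{equation}

Fix a criterion $i$ and a stage. The periods during which ledger $i$ is open
are disjoint, and the potential is nonincreasing. It is at most $n^{3k}$
initially and at least $n^{-k}$ at every $\textsc{Reveal}$. Hence the product
of the ratios $\Phi/\Phi_i^{\mathrm{open}}$ in~\eqref{eq:reveal}, over all
moves $\textsc{Reveal}(i)$ in the stage, is at least $n^{-4k}$.

At $\textsc{Stop}$, the algorithm draws the remaining pending terms with
probability at least $m^{-t}$, while their guided probabilities are at most
one. The coin contributes $1/2$. Choosing the returned test contributes at
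least $n^{-3k}$. Alternatively, choosing the types and the labels contributes
at least $2^{-kt}k^{-k}$.

Apart from the telescoping ratios and the choices inside $\textsc{Stop}$, every
round contributes $2^{-O(B+k+\log t)}$. A stage has $O(Btk\log n)$ rounds. As
$n\ge k\ge2$, its total contribution is at least
\[
  n^{-O(Btk(B+k+\log t))}\cdot n^{-4kt}\cdot n^{-O(kt)}\cdot m^{-t}.
\]
Multiplying over fewer than $k$ stages proves the lemma.
\end{proof}

\begin{theorem}[Multicriteria hypergraph partitioning]
\label{thm:main}
There is a $\gamma=O\bigl(Btk^2(B+k+\log t)\bigr)$ such that the following
holds for every instance with $t$ criteria and $m$ terms, all $B$-regular.
Algorithm~\ref{alg:partition} runs in $n^{O(k)}(BtL)^{O(1)}$ time and returns a
$k$-partition $\cQ$. For every $k$-partition $\cP^*$,
\[
  \Pr\bigl[\cost(\cQ)\le\cost(\cP^*)\bigr]\ge n^{-\gamma}m^{-kt}.
\]
\end{theorem}

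\begin{proof}
The running time is Lemma~\ref{lem:time}. Take $\cP^*$ as the target. The
successful guided runs have total probability at least $2^{-k}\ge n^{-k}$, and
each returns a partition of cost at most $\cost(\cP^*)$. Their transcripts
describe disjoint events for the algorithm. Summing Lemma~\ref{lem:guessing}
over these runs proves the bound with $\gamma:=\gamma_0+k$.
\end{proof}

\begin{corollary}[The Pareto front]
\label{cor:front}
The Pareto front has at most $K:=n^\gamma m^{kt}$ points. For $0<\delta<1$, one
can compute it, with a $k$-partition attaining each point, with probability at
least $1-\delta$ using $\lceil K\ln(K/\delta)\rceil$ runs of
Algorithm~\ref{alg:partition}.
\end{corollary}

\begin{proof}
If $\cost(\cP^*)$ is on the front and $\cost(\cQ)\le\cost(\cP^*)$, then the two
vectors are equal. One run thus attains each point of the front with
probability at least $1/K$, and these events are disjoint. This bounds the
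number of points. A union bound shows that the stated number of independent
runs attains all of them with probability at least $1-\delta$. Keep the outputs
with minimal cost vectors.
\end{proof}

Scanning the front minimizes any efficiently computable nondecreasing function
of the criteria, subject to any upper bounds on them.

\begin{corollary}[Concave penalties]
\label{cor:concave}
Fix $k$ and $t$. Suppose that the input gives, for each hyperedge and each
criterion, a nondecreasing concave function $\varphi$ on $[k]$ with
$\varphi(1)=0$. Then the Pareto front has polynomial size and can be computed
in randomized polynomial time. In particular, this holds for Hypergraph $k$-Cut
with $t$ weight functions.
\end{corollary}

\begin{proof}
Put $\Delta_j:=\varphi(j+1)-\varphi(j)$ for $j<k$, and $\Delta_k:=0$. Then
\[
  \varphi(\lambda)=\sum_{j=1}^{k-1}(\Delta_j-\Delta_{j+1})\min\{\lambda-1,j\}.
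\]
The coefficients are nonnegative, and every nonzero summand is a
$(k-1)$-regular term. Apply Corollary~\ref{cor:front}.
\end{proof}

\section{Completing the Classification}
\label{sec:dichotomy}

The No-Rainbow problem takes a set $X$ and a family $\mathcal T$ of
three-element subsets of $X$. It asks for a partition of $X$ into three
nonempty classes such that no member of $\mathcal T$ meets all three.
Zhuk~\cite{Zhu21} proved that this problem is NP-complete.

\begin{lemma}[Hardness of a delayed rise]
\label{lem:hardness}
Let $\psi$ be nondecreasing on $[k]$ with $\psi(1)=0$, and suppose
$\psi(j)=\psi(j+1)<\psi(j+2)$. Then $\psi$-Partition is NP-hard, even with
polynomially bounded integral weights.
\end{lemma}

\begin{proof}
Let $(X,\mathcal T)$ be a No-Rainbow instance with $|X|\ge3$. Add a set $J$ of
$k-3$ new vertices and put $V:=X\cup J$. Since $j+2\le k$, we can fix
$J_0\subseteq J$ with $|J_0|=j-1$. For every $T\in\mathcal T$, create the
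hyperedge $T\cup J_0$ with weight one.

\paragraph{Case 1: $j=1$.}
A $k$-partition has cost zero exactly when no member of $\mathcal T$ meets
three parts. A No-Rainbow solution gives such a partition by making the
vertices of $J$ singleton parts. Conversely, in any $k$-partition at least
three parts meet $X$. If its cost is zero, merging their intersections with $X$
into exactly three classes gives a No-Rainbow solution.

\paragraph{Case 2: $j\ge2$.}
For every $J'\subseteq J$ with $|J'|=j-2$, add the hyperedge $X\cup J'$ with an
integral weight $M$ satisfying
\[
  M\bigl(\psi(j+2)-\psi(j+1)\bigr)>|\mathcal T|\,\psi(j).
\]
Let $h$ be the number of these hyperedges. The number $h$ is a constant, and we
can take $M=O(|\mathcal T|+1)$. We claim that the No-Rainbow instance is
solvable exactly when the optimum is at most
\[
  \Theta:=hM\psi(j+1)+|\mathcal T|\,\psi(j).
\]

Only $k-j-1$ vertices lie outside $X\cup J'$. This hyperedge therefore meets at
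least $j+1$ parts, with equality exactly when every vertex of $J\setminus J'$
is a singleton part. Since $|J|\ge j-1$, each vertex of $J$ lies outside some
$J'$. If a vertex of $J$ is not a singleton part, the cost is consequently at
least $hM\psi(j+1)+M(\psi(j+2)-\psi(j+1))>\Theta$.

If all vertices of $J$ are singleton parts, then $X$ is divided into exactly
three parts, and the added hyperedges cost $hM\psi(j+1)$. The hyperedge
$T\cup J_0$ meets $j-1+\lambda(T,\cP)$ parts. It costs $\psi(j)$ when $T$ meets
at most two parts, and $\psi(j+2)>\psi(j)$ otherwise. This proves the claim.
\end{proof}

\begin{theorem}[Dichotomy]
\label{thm:dichotomy}
Fix $k\ge2$, $t\ge1$, and a finite family $\Psi$ of nondecreasing functions
$\psi\colon[k]\to\mathbb Q$ with $\psi(1)=0$. Consider instances with $t$
criteria in which every term has a penalty function $c\,\psi$, where $c\ge0$
and $\psi\in\Psi$.
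\begin{enumerate}[(a)]
\item If no member of $\Psi$ has a delayed rise, then the Pareto front has
polynomial size and can be computed, with high probability, in randomized
polynomial time.
\item Otherwise, minimizing a single criterion is NP-hard.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (b) is Lemma~\ref{lem:hardness}. For (a), discard the terms that are
identically zero. If none remains, every partition is optimal. In a function
without a delayed rise, a zero increment is followed only by zero increments.
Every remaining term is therefore $B$-regular, where $B$ is any integer at
least the largest ratio of $\psi(k)$ to the smallest positive increment of
$\psi$, over all nonzero $\psi\in\Psi$. This constant depends only on $\Psi$.
Apply Corollary~\ref{cor:front}.
\end{proof}

The exponent in Theorem~\ref{thm:main} cannot be replaced by a running time
polynomial in $B$, unless $\mathrm{NP}=\mathrm{RP}$. To see this, take $k=3$
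and give every triple of a No-Rainbow instance the penalties
$(0,1,|\mathcal T|+1)$. For $|\mathcal T|\ge1$, these terms are
$(|\mathcal T|+1)$-regular. The optimum is at most $|\mathcal T|$ exactly when
the instance is solvable.

Finally, we justify the claim from the introduction that the tractable side of
the dichotomy extends beyond submodular partitioning.

\begin{observation}[Objectives that are not sums over parts]
\label{obs:nonseparable}
Let $k\ge4$ and $\psi(2)+\psi(4)\ne2\psi(3)$. There is a hypergraph with one
hyperedge for which no set function $f$ satisfies
$\psi(\lambda(e,\cP))=\sum_{P\in\cP}f(P)$ for all $k$-partitions $\cP$, even up
to an additive constant.
\end{observation}

\begin{proof}
Let $e=\{a,b,c,d\}$, and add $k$ further vertices, one in each part. Place $a$
in part $1$ and $c$ in part $3$. Independently place $b$ in part $1$ or $2$,
and $d$ in part $3$ or $4$. The first choice affects only parts $1$ and $2$,
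and the second affects only parts $3$ and $4$. In a sum over parts, their
effects must add. The four resulting partitions have $\lambda=2,3,3,4$, which
forces $\psi(2)+\psi(4)=2\psi(3)$.
\end{proof}

Both $\lambda(\lambda-1)$ and $\min\{\lambda-1,2\}$ violate this identity, and
neither has a delayed rise.

\end{document}
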